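\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\us}{\underline{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Discrete spherical averages]{Discrete spherical averages:\\ the weak-type endpoint and dimension-free bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spherical maximal operator on $\Z^d$, $d\ge5$, is of weak type $(p,p)$ at the critical exponent $p=d/(d-2)$, where only a restricted weak-type estimate was known. We also show that for every larger $p$ its $\ell^p$ norm is bounded in terms of $p-d/(d-2)$ alone. Thus the dimension-free estimates, previously known for $p\ge2$, hold in the whole range of boundedness. Both proofs start from the circle method. The first rests on a gain obtained by averaging over denominators, the second on a maximal inequality for discrete Gaussians with a complex parameter.
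\end{abstract}

\maketitle

\section{Introduction}

Once the range of exponents of a maximal inequality has been found, two questions remain: what survives at the end of the range, and how the bound depends on the dimension. For the spherical maximal function in $\R^d$ both have classical answers. Our aim is to answer them for its analogue in $\Z^d$.

We begin with the continuous case. Let $d\sigma_\lambda$ be the rotation-invariant probability measure on the sphere of radius $\lambda$, and put $\mathcal A_\star f=\sup_{\lambda>0}|f*d\sigma_\lambda|$. Stein's theorem \cite{S2} states that
\begin{equation}\label{stein}
\|\mathcal A_\star f\|_{L^p(\R^d)}\le C_{p,d}\|f\|_{L^p(\R^d)}\qquad\text{if } d\ge3\text{ and } p>\frac d{d-1}.
\end{equation}
For fixed $p$ the constant stays bounded as $d\to\infty$; see \cite{SS}. At $p=d/(d-1)$ the operator is of restricted weak type \cite{B}, but not of weak type.

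On $\Z^d$ one considers, for $\lambda^2$ a positive integer,
\[
A_\lambda f(x)=\frac1{N(\lambda)}\sum_{y\in\Z^d,\ |y|=\lambda}f(x-y),\qquad A_\star f=\sup_\lambda|A_\lambda f|,
\]
where $N(\lambda)$ is the number of terms in the sum. For $d\ge5$ there are positive constants $c_d,C_d$ with
\begin{equation}\label{count}
c_d\lambda^{d-2}\le N(\lambda)\le C_d\lambda^{d-2};
\end{equation}
see \cite{G}. Write
\[
p_d=\frac d{d-2}.
\]
Building on \cite{M}, Magyar, Stein and Wainger \cite{MSW} proved that $A_\star$ is bounded on $\ell^p(\Z^d)$ when $d\ge5$ and $p>p_d$, and that for finite $p$ both conditions are necessary. We sharpen their theorem in two ways.

\begin{theorem}\label{T1}
Let $d\ge5$. Then $A_\star$ is of weak type $(p_d,p_d)$: for all $f\in\ell^{p_d}(\Z^d)$ and $\alpha>0$,
\[
\#\{x\in\Z^d: A_\star f(x)>\alpha\}\le C_d\,\alpha^{-p_d}\sum_{x\in\Z^d}|f(x)|^{p_d}.
\]
\end{theorem}

\begin{theorem}\label{T2}
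There is an absolute constant $C$ such that, for all $d\ge5$ and $p_d<p\le\infty$,
\[
\|A_\star f\|_{\ell^p(\Z^d)}\le C\max\{1,(p-p_d)^{-13}\}\,\|f\|_{\ell^p(\Z^d)}.
\]
In particular, for each $p>1$ the $\ell^p$ norm of $A_\star$ is bounded uniformly over all $d\geq5$ for which it is finite.
\end{theorem}

Theorem \ref{T1} is optimal among Lorentz spaces: the domain cannot be enlarged, and the target cannot be made smaller. It also determines the exact growth of the norm in a fixed dimension.

\begin{corollary}
For $d\ge5$ and $p_d<p\le2$, the norm of $A_\star$ on $\ell^p(\Z^d)$ lies between two positive multiples of $(p-p_d)^{-1/p_d}$, the multiples depending only on $d$.
\end{corollary}

The examples behind these assertions are in Section 9. We do not claim that the exponent $13$ is sharp, and we do not know whether the constant in Theorem \ref{T1} is bounded in $d$. Our methods also leave open the problem in $\Z^4$ with $\lambda^2$ restricted to be odd.

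The best previous endpoint result is that of Ionescu \cite{I}, who proved the inequality of Theorem \ref{T1} for characteristic functions. Kesler, Lacey and Mena \cite{KLM} later obtained a sparse form of it, again for characteristic functions. The possibility of removing this restriction is raised in \cite{H}. Dimension-free bounds for $p\ge2$ were proved for dyadic radii by Mirek, Szarek and Wr\'obel \cite{MSzW1}, for small radii by Niksi\'nski and Wr\'obel \cite{NW}, and recently for the full operator $A_\star$ by Hormozi, Niksi\'nski and Wr\'obel \cite{HNW}. The last paper leaves open the range $p<2$, the obstacle being the large radii. It also proves dimension-free bounds for discrete balls for all $p>1$ (see also \cite{JS}). These follow anew from Theorem \ref{T2}, since an average over a ball is a convex combination of averages over spheres.

Both proofs write $A_\lambda$ as an integral of convolutions with the quadratic phases $e^{2\pi it|y|^2}$. The estimates for theta functions that we need are collected in Section 2.

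The proof of Theorem \ref{T1} then has three stages. At $p=p_d$ the known estimates give a bound $O(1)$ for the fractions $t=a/q$ in each dyadic block $Q\le q<2Q$, and such bounds cannot be summed. In Section 3 we gain a power of $Q$ by averaging over $q$. The reason for the gain is that the lattices $q\Z^d$ overlap very little away from the origin. In Section 4 we deduce that the main term is of \emph{strong} type $(p_d,p_d)$; here we use the idea, from \cite{MSW}, of factoring each of its pieces into an arithmetic operator and a sampled continuous one. In Section 5 we show that the error term is of weak type.

For Theorem \ref{T2}, the values of $t$ near $0$ and $1/2$ lead to discrete Gaussians with a complex parameter. In Section 6 we prove a dimension-free maximal inequality for these, which extends the theorem of \cite{MSzW2} on real parameters. In Sections 7 and 8 we show that the other values of $t$, at all radii together, contribute an amount that is exponentially small in $\min(d,\lambda^2)$. The saddle-point normalization, the role of $t=1/2$, and estimates of the kind in Lemmas \ref{gap} and \ref{quot} appear already in \cite{HNW}, and related ones in \cite{JS}. We include proofs of the versions that we use.

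\section{Theta functions}

We write $e(u)=e^{2\pi iu}$, $\T=\R/\Z$ and $\hat f(\xi)=\sum_yf(y)e(-y\cdot\xi)$. The symbol $\|\xi\|$, without a subscript, is the Euclidean distance from $\xi$ to the integer lattice. The Hardy--Littlewood maximal operator over balls in $\Z^d$ is denoted by $\mathcal M$. The letters $C,c$ stand for positive \emph{absolute} constants, and $X\approx Y$ means $cY\le X\le CY$. The notation $X\lesssim Y$ allows a constant depending on $d$; it is not used in the proof of Theorem \ref{T2}. It suffices throughout to consider finitely supported $f$.

For $\Re z>0$ and $\xi\in\R$ let
\[
\theta(z,\xi)=\sum_{m\in\Z}e^{-2\pi zm^2}e(m\xi),\qquad\theta(z)=\theta(z,0).
\]
For $s>0$ and $t\in\R$ put $\us=\min(s,1)$ and
\[
\mu_{s,t}(\xi)=\frac{\theta(s-it,\xi)}{\theta(s)},\qquad \gamma_{s,t}(y)=\theta(s)^{-d}e^{-2\pi s|y|^2}e(t|y|^2),\quad y\in\Z^d.
\]
Then $|\mu_{s,t}|\le1$, $\|\gamma_{s,t}\|_1=1$, and $\hat\gamma_{s,t}(\xi)=\prod_{j=1}^d\mu_{s,t}(\xi_j)$.

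If $s\le1$, Dirichlet's theorem allows us to write every $t\in\T$ as
\begin{equation}\label{dir}
t=\frac aq+s\tau,\qquad 1\le a\le q,\quad (a,q)=1,\qquad H:=q(1+|\tau|)\le2s^{-1/2}.
\end{equation}
Sums over $a$ will always run over $1\le a\le q$ with $(a,q)=1$. The Gauss sums
\[
G(a/q,\ell)=q^{-1}\sum_{m\bmod q}e\big((am^2+\ell m)/q\big)
\]
satisfy the standard bound $|G|\le\min(1,(2/q)^{1/2})$.

\begin{lemma}\label{weyl}
Let $s\le1$, let $t$ be as in \eqref{dir}, and let $\ell$ be an integer nearest to $q\xi$. Then
\begin{gather}
|\mu_{s,t}(\xi)|\le CH^{-1/2}\exp\big(-c\|q\xi\|^2/(sH^2)\big),\label{w1}\\
|\mu_{s,t}(\xi)-(1-i\tau)^{-1/2}G(a/q,\ell)|\le C\big(\|q\xi\|^2/s+sH^2\big).\label{w2}
\end{gather}
\end{lemma}

\begin{proof}
Put $z=s(1-i\tau)$. Poisson summation, as in \cite[(5.3)]{MSW}, gives
\[
\theta(s-it,\xi)=(2z)^{-1/2}\sum_{k\in\Z}G(a/q,k)\exp\Big(-\frac{\pi(q\xi-k)^2}{2q^2z}\Big).
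\]
Here $\Re\,(q^2z)^{-1}\ge(sH^2)^{-1}\ge1/4$. Also $1\le(2s)^{1/2}\theta(s)\le1+Cs$. This proves \eqref{w1}. For \eqref{w2}, the terms with $k\ne\ell$ contribute $O(e^{-c/(sH^2)})=O(sH^2)$, and in the term $k=\ell$ the exponential differs from $1$ by at most $C\|q\xi\|^2/s$.
\end{proof}

The constant in \eqref{w1} will be raised to the power $d$, so for small $H$ we need a bound strictly less than $1$.

\begin{lemma}\label{gap}
For all $s>0$ and $t,\xi\in\R$,
\[
|\mu_{s,t}(\xi)|\le\exp\big(-ce^{-2\pi s}\min(1,\|2t\|/\us)^2\big).
\]
When $\xi=0$ the same holds with $\|t\|$ in place of $\|2t\|$.
\end{lemma}

\begin{proof}
Write $\mu_{s,t}(\xi)=(1-\eta)e(\beta)$ with $0\le\eta\le1$, and put $g(m)=e^{-2\pi sm^2}/\theta(s)$ and $u(m)=\|tm^2+\xi m-\beta\|$. Then
\[
\eta=\sum_mg(m)\big(1-\cos2\pi u(m)\big)\ge8\sum_mg(m)u(m)^2,
\]
and it is enough to bound $\eta$ from below. If $s\ge1$, then $g(m)\ge ce^{-2\pi s}$ for $|m|\le1$. We conclude from $\|2t\|\le u(1)+2u(0)+u(-1)$ and, when $\xi=0$, from $\|t\|\le u(1)+u(0)$.

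If $s<1$, let $L=\lceil s^{-1/2}\rceil$, so that $g(m)\ge c/L$ for $|m|\le3L$. For $1\le h,h'\le L$,
\[
\|2thh'\|\le u(m+h+h')+u(m+h)+u(m+h')+u(m).
\]
Squaring and averaging over $1\le m\le L$ gives $\|2thh'\|^2\le C\eta$. For every real $\alpha$ we have $\max_{1\le h\le L}\|h\alpha\|\ge\frac14\min(1,L\|\alpha\|)$: take $h=L$ if $L\|\alpha\|\le\frac12$, and $h=\lfloor1/(2\|\alpha\|)\rfloor$ otherwise. Using this twice we get $\min(1,L^2\|2t\|)^2\le C\eta$, which is the first assertion.

When $\xi=0$ we also have $\|t\|\le u(m+1)+u(m)+\|2tm\|$, and averaging gives $\|t\|^2\le C\eta$. This settles the case $\|t\|>\frac14$, while for $\|t\|\le\frac14$ we have $\|2t\|=2\|t\|$.
\end{proof}

Finally we normalize the Gaussians analytically. Jacobi's triple product shows that $\theta(z)\ne0$ and
\begin{equation}\label{jac}
\frac{\theta(z,\xi)}{\theta(z)}=\prod_{m\ge1}\big(1-a_m(z)\sin^2\pi\xi\big),\qquad a_m=\frac{4W_m}{(1+W_m)^2},\quad W_m=e^{-2\pi(2m-1)z}.
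\end{equation}
Put
\[
\Gamma_z(y)=\theta(z)^{-d}e^{-2\pi z|y|^2},\qquad T(s)=\frac1{e^{2\pi s}-1},\qquad\omega(\xi)=\sum_{j=1}^d\sin^2\pi\xi_j.
\]

\begin{lemma}\label{quot}
There is an absolute $\delta_0>0$ such that, if $z=s-it$ and $|t|\le\delta_0\us$, then
\[
|\hat\Gamma_z(\xi)|\le e^{-cT(s)\omega(\xi)},\qquad|\hat\Gamma_z(\xi)-1|\le CT(s)\omega(\xi).
\]
\end{lemma}

\begin{proof}
We have $0<a_m(s)\le1$ and $\sum_ma_m(s)\approx T(s)$. For $|\arg z|\le\pi/4$ we have $|1+W_m|\ge c$, and so $|a_m'(z)|\le Cm|W_m|$. Hence
\[
\sum_m|a_m(z)-a_m(s)|\le C|t|\sum_mme^{-2\pi(2m-1)s}\le C\delta_0T(s).
\]
With $x=\sin^2\pi\xi_j$ we have $|1-a_m(z)x|\le1-a_m(s)x+|a_m(z)-a_m(s)|x$. So for small $\delta_0$ the product \eqref{jac} has modulus at most $e^{-cT(s)x}$. It differs from $1$ by at most $\min(2,e^{CT(s)x}-1)\le C'T(s)x$. Now multiply over $j$, using for the second estimate that all factors have modulus at most $1$.
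\end{proof}

\section{Averaging over the denominators}

In Sections 3--5 we fix $d\ge5$ and $p=p_d$. Note that $p<2$ and
\[
d\Big(\frac2p-1\Big)=d-4,\qquad p-2=\frac{4-d}{d-2}.
\]

For a fixed $w\in C_c^\infty(\R^d)$ and $\Lambda\ge1$, consider the kernels
\[
K^w_{\Lambda,t}(y)=\Lambda^{-d}w(y/\Lambda)e(t|y|^2).
\]
If $t$ is as in \eqref{dir} with $s=\Lambda^{-2}$, then
\begin{equation}\label{smooth}
|\hat K^w_{\Lambda,t}(\xi)|\lesssim H^{-d/2}\Big(1+\frac\Lambda H\|q\xi\|\Big)^{-d}.
\end{equation}
To see this, write $w(y)=e^{-2\pi|y|^2}\int v(\zeta)e(\zeta\cdot y)\,d\zeta$ with $v$ a Schwartz function. Then
\[
\hat K^w_{\Lambda,t}(\xi)=\Lambda^{-d}\theta(s)^d\int v(\zeta)\,\hat\gamma_{s,t}(\xi-\zeta/\Lambda)\,d\zeta .
\]
Now use \eqref{w1}, the bound $\theta(s)\le C\Lambda$, and the inequality $\frac\Lambda H\|q\xi\|\le\frac\Lambda H\|q(\xi-\zeta/\Lambda)\|+|\zeta|$.

Earlier arguments discard the last factor in \eqref{smooth}. The next proposition shows what is gained by keeping it and summing over $q$. The point is that the exponent $9/10$ is less than $1$.

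\begin{proposition}\label{avg}
For $H\ge1$ and $L\ge1/2$,
\[
\sum_{q\le H}\int_{\T^d}|\hat f(\xi)|^2(1+L\|q\xi\|)^{-2d}\,d\xi\lesssim HL^{-d}\|f\|_2^2+H^{9/10}L^{4-d}\|f\|_p^2.
\]
\end{proposition}

\begin{proof}
The Euclidean Fourier transform of $e^{-|y|}$ is a positive multiple of $(1+4\pi^2|\xi|^2)^{-(d+1)/2}$. So by Poisson summation
\[
(1+L\|q\xi\|)^{-2d}\lesssim L^{-d}\sum_{y\in\Z^d}e^{-|y|/L}e(qy\cdot\xi).
\]
The left side in the proposition is therefore bounded by a multiple of
\[
L^{-d}\sum_{q\le H}\sum_{y\in\Z^d}e^{-|y|/L}\sum_x|f(x)||f(x+qy)|.
\]
The terms with $y=0$ give at most $HL^{-d}\|f\|_2^2$. The others give $L^{-d}\sum_{v}\kappa(v)\sum_x|f(x)||f(x+v)|$, where $\kappa(0)=0$ and
\[
\kappa(v)=\sum_{q\le H,\ v\in q\Z^d}e^{-|v|/(qL)},\qquad v\neq0 .
\]
Let $r=d/4>1$, so that $2/p+1/r=2$. By Young's inequality these terms contribute at most $L^{-d}\|\kappa\|_r\|f\|_p^2$.

Now $\kappa(v)$ is at most the number of divisors of $\gcd(v)$, the greatest common divisor of the coordinates of $v$. Hence $\kappa(v)^{r-1}\lesssim\gcd(v)^{1/10}$, and
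\[
\|\kappa\|_r^r=\sum_{q\le H}\sum_{y\ne0}e^{-|y|/L}\kappa(qy)^{r-1}\lesssim H^{11/10}\sum_{g\ge1}g^{1/10}\sum_{y'\ne0}e^{-g|y'|/L}\lesssim H^{11/10}L^d,
\]
because the innermost sum is $\lesssim(L/g)^d$. Since $\frac{11}{10}\cdot\frac4d<\frac9{10}$, we get $\|\kappa\|_r\lesssim H^{9/10}L^4$.
\end{proof}

\section{The main term}

The finitely many operators $A_\lambda$ with $\lambda<4$ are contractions, so we may assume $\lambda\ge4$. Let $\Lambda$ be the power of $2$ with $\Lambda\le\lambda<2\Lambda$, and put $R=\Lambda^{1/8}$. Fix a smooth $w$ equal to $1$ for $|y|\le2$ and supported in $|y|\le3$, and write $K_{\Lambda,t}=K^w_{\Lambda,t}$. By \eqref{count} we may replace $A_\lambda$ by
\[
\tilde A_\lambda f=\Lambda^{2-d}\sum_{|y|=\lambda}f(\cdot-y)=\Lambda^2\int_\T e(-\lambda^2t)\,K_{\Lambda,t}*f\,dt .
\]
Take a smooth $\phi$ with $\one_{[-1,1]}\le\phi\le\one_{[-2,2]}$, and set
\[
\chi_\Lambda(t)=\sum_{q\le R}\sum_a\sum_{m\in\Z}\phi\big(\Lambda^2(t-a/q-m)/R\big).
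\]
The terms have disjoint supports, since $4R\Lambda^{-2}<R^{-2}$. Thus $0\le\chi_\Lambda\le1$. The main term is
\[
M_\lambda f=\Lambda^2\int_\T\chi_\Lambda(t)\,e(-\lambda^2t)\,K_{\Lambda,t}*f\,dt .
\]

\begin{proposition}\label{main}
With $p=p_d$, we have $\big\|\sup_\lambda|M_\lambda f|\big\|_p\lesssim\|f\|_p$.
\end{proposition}

Carrying out the integration, we find that the kernel of $M_\lambda$ is
\[
\sum_{q\le R}\sum_ae(-a\lambda^2/q)\,e(a|y|^2/q)\,h_\lambda(y),\qquad h_\lambda(y)=R\Lambda^{-d}w(y/\Lambda)\,\check\phi\big(R(|y|^2-\lambda^2)/\Lambda^2\big),
\]
where $\check\phi(u)=\int\phi(t)e(tu)\,dt$. As a function on $\R^d$, $h_\lambda$ satisfies
\begin{equation}\label{hb}
|h_\lambda(y)|\lesssim\tilde h_\lambda(y):=R\Lambda^{-d}\Big(1+\frac R\Lambda\big||y|-\lambda\big|\Big)^{-d-1},\qquad|\nabla h_\lambda|\lesssim R^2\Lambda^{-d-1}.
\end{equation}

We now separate the two factors. Fix a nonnegative $\psi\in C_c^\infty(\R^d)$ whose integer translates sum to $1$, and let
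\[
b_{a/q}(y)=K^\psi_{q^2,a/q}(y)=q^{-2d}\psi(y/q^2)\,e(a|y|^2/q).
\]
Since $\sum_{m\in\Z^d}\psi(y/q^2-m/q)=q^d$, we have
\[
q^d\sum_{v\in q\Z^d}b_{a/q}(y-v)=e(a|y|^2/q),\qquad q^d\sum_{v\in q\Z^d}|b_{a/q}(y-v)|=1,
\]
and only $v$ with $|y-v|\lesssim q^2$ occur. So by \eqref{hb}, for $q\le R$,
\[
\Big|e(a|y|^2/q)h_\lambda(y)-q^d\sum_{v\in q\Z^d}h_\lambda(v)b_{a/q}(y-v)\Big|\lesssim R^4\Lambda^{-d-1},
\]
and the left side vanishes unless $|y|\lesssim\Lambda$. There are at most $R^2$ fractions, and $R^6\le\Lambda$. Consequently
\begin{equation}\label{fact}
\sup_\lambda|M_\lambda f|\lesssim\mathcal Mf+\sum_{q\ge1}\sum_aS_q(b_{a/q}*f),
\end{equation}
where
\[
S_qF(x)=\sup_{\lambda:\ R\ge q}\ q^d\sum_{v\in q\Z^d}\tilde h_\lambda(v)|F(x-v)|.
\]
Proposition \ref{main} follows at once from \eqref{fact} and the next two lemmas.

\begin{lemma}
$\|S_qF\|_p\lesssim\|F\|_p$, uniformly in $q$.
\end{lemma}

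\begin{proof}
The operator acts separately on each coset of $q\Z^d$. Fix a coset, and let $\tilde F$ be the function on $\R^d$ equal to $|F(x)|$ on $x+[0,q)^d$, for each $x$ in the coset. Since $q\le R\le\Lambda/R$, the function $\tilde h_\lambda$ changes by a bounded factor under translations of length $\lesssim q$. It is also radial, with integral $\lesssim1$. Hence for $x$ in the coset and $x'\in x+[0,q)^d$,
\[
S_qF(x)\lesssim\sup_\lambda\tilde h_\lambda*\tilde F(x')\lesssim\mathcal A_\star\tilde F(x').
\]
As $p>d/(d-1)$, we may apply \eqref{stein} and then sum over the cosets.
\end{proof}

\begin{lemma}
For every integer $Q\ge1$,
\[
\sum_{Q\le q<2Q}\sum_a\|b_{a/q}*f\|_p\lesssim Q^{-1/20}\|f\|_p.
\]
\end{lemma}

\begin{proof}
All sums over $q,a$ in this proof are over the indicated range, which contains at most $4Q^2$ fractions. By \eqref{smooth} with $\Lambda=q^2$ and $H=q$, we have $|\hat b_{a/q}(\xi)|\lesssim Q^{-d/2}(1+Q\|q\xi\|)^{-d}$. Proposition \ref{avg} and the inequality $\|g\|_2\le\|g\|_p$ then give, for any $g$,
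\[
\sum_{q,a}\|b_{a/q}*g\|_2^2\lesssim Q^{1-d}\,Q^{9/10}Q^{4-d}\|g\|_p^2=Q^{6-2d-1/10}\|g\|_p^2.
\]
Tile $\Z^d$ by cubes $B$ of side $Q^2$. On $B$ the functions $b_{a/q}*f$ depend only on $g=f\one_{B^*}$, where $B^*$ is a fixed dilate of $B$. H\"older's inequality over the at most $4Q^{2d+2}$ pairs $(x,a/q)$ gives
\[
\Big(\sum_{q,a}\sum_{x\in B}|b_{a/q}*f(x)|^p\Big)^{1/p}\lesssim Q^{(2d+2)(\frac1p-\frac12)}\,Q^{3-d-\frac1{20}}\|f\one_{B^*}\|_p=Q^{\frac2p-2-\frac1{20}}\|f\one_{B^*}\|_p.
\]
We sum the $p$-th powers over $B$. A last application of H\"older's inequality, over the fractions, costs a factor $(4Q^2)^{1-1/p}$ and completes the proof.
\end{proof}

\section{The error term}

For each $\Lambda$ choose, measurably in $t$, a representation \eqref{dir} with $s=\Lambda^{-2}$, and call the resulting quantities $q(t)$ and $H(t)$. If $H(t)\le R$ then $\chi_\Lambda(t)=1$. So for $\Lambda\le\lambda<2\Lambda$,
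\[
|\tilde A_\lambda f-M_\lambda f|\le E_\Lambda f:=\Lambda^2\int_{H(t)>R}|K_{\Lambda,t}*f|\,dt .
\]

\begin{proposition}\label{err}
$\|E_\Lambda f\|_2\lesssim\Lambda^{2-d/2}\big(\|f\|_2+\Lambda^{-1/160}\|f\|_p\big)$.
\end{proposition}

We first show how this gives Theorem \ref{T1}. By Proposition \ref{main} and homogeneity, it suffices to prove
\begin{equation}\label{weakE}
\#\{x:\sup_\Lambda E_\Lambda f(x)>1\}\lesssim\|f\|_p^p.
\end{equation}
For each $\Lambda$, tile $\Z^d$ by cubes $B$ of side $\Lambda$, and let $B^*$ be the concentric cube of side $7\Lambda$. On $B$ we have $E_\Lambda f=E_\Lambda(f\one_{B^*})$. Call $B$ heavy if $\sum_{B^*}|f|^p>\Lambda^d$, and let $\Omega$ be the union of the heavy cubes of all sizes. On $\Omega$ we have $\mathcal M(|f|^p)\gtrsim1$. So the weak type $(1,1)$ inequality for $\mathcal M$ gives $\#\Omega\lesssim\|f\|_p^p$.

If $B$ is not heavy, then $g=f\one_{B^*}$ satisfies $|g|\le\Lambda^{d-2}$ and $\|g\|_p^2\le\Lambda^{d-4}\|g\|_p^p$. We apply Proposition \ref{err} to $g$ and sum over these cubes, obtaining
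\[
\sum_{x\notin\Omega}E_\Lambda f(x)^2\lesssim\Lambda^{4-d}\sum_{x:\ |f(x)|\le\Lambda^{d-2}}|f(x)|^2+\Lambda^{-1/80}\|f\|_p^p.
\]
For fixed $x$ with $f(x)\ne0$, the sum of $\Lambda^{4-d}$ over the dyadic $\Lambda$ with $\Lambda^{d-2}\ge|f(x)|$ is $\lesssim|f(x)|^{p-2}$. Therefore
\[
\sum_{x\notin\Omega}\sum_\Lambda E_\Lambda f(x)^2\lesssim\|f\|_p^p,
\]
and Chebyshev's inequality yields \eqref{weakE}.

\begin{proof}[Proof of Proposition \ref{err}]
Let $H$ run over the powers of $2$ with $R<H\le2\Lambda$, and put $I_H=\{t:H/2<H(t)\le H\}$. These sets cover the region of integration. On $I_H$ we have $q(t)\le H$, and the part of $I_H$ where $q(t)=q$ has measure at most $2H\Lambda^{-2}$. In particular $|I_H|\le2H^2\Lambda^{-2}$. We use in turn the Cauchy--Schwarz inequality, \eqref{smooth}, and Proposition \ref{avg} with $L=\Lambda/H$:
\begin{align*}
\Big\|\Lambda^2\int_{I_H}|K_{\Lambda,t}*f|\,dt\Big\|_2^2&\le2H^2\Lambda^2\int_{I_H}\|K_{\Lambda,t}*f\|_2^2\,dt\\
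&\lesssim H^{3-d}\sum_{q\le H}\int_{\T^d}|\hat f(\xi)|^2(1+L\|q\xi\|)^{-2d}\,d\xi\\
&\lesssim\Lambda^{4-d}\big((H/\Lambda)^4\|f\|_2^2+H^{-1/10}\|f\|_p^2\big).
\end{align*}
Take square roots and sum over $H$, noting that $R^{-1/20}=\Lambda^{-1/160}$.
\end{proof}

The proof of Theorem \ref{T1} is complete.

\section{Gaussians with a complex parameter}

In Sections 6--8 all constants are absolute, and $p$ is no longer fixed at $p_d$. We write $p'=p/(p-1)$.

\begin{proposition}\label{sector}
For $d\ge1$ and $1<p\le2$,
\[
\Big\|\sup_{s>0}\ \sup_{|t|\le c\,\us/p'}|\Gamma_{s-it}*f|\Big\|_p\le C(p')^6\|f\|_p.
\]
\end{proposition}

For $t=0$, and with an unspecified dependence on $p$, this is the maximal theorem of \cite{MSzW2}. Our proof does not rely on that result. It combines the bootstrap argument of \cite{NSW} and \cite{DR} with the interpolation by which Stein \cite[Ch.~III]{S1} continues a semigroup into a sector.

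Let $P_T$ be the operator with multiplier $e^{-T\omega(\xi)}$, and put $\Delta_k=P_{2^k}-P_{2^{k+1}}$ for $k\in\Z$. Then $\sum_k\Delta_kf=f$ in $\ell^2$. The $P_T$ form a symmetric Markov semigroup. By Rota's theorem \cite[Ch.~IV]{S1}, the functions $P_Tf$, with $T$ in any arithmetic progression starting at $0$, are the images of a reverse martingale under a single conditional expectation. The inequalities of Doob and Burkholder \cite{Bu} therefore give
\begin{equation}\label{LP}
\big\|\sup_{T>0}|P_Tf|\big\|_r\le r'\|f\|_r,\qquad\Big\|\Big(\sum_k|\Delta_kf|^2\Big)^{1/2}\Big\|_r\le r'\|f\|_r\qquad(1<r\le2).
\end{equation}

\begin{proof}[Proof of Proposition \ref{sector}]
We first map a strip onto the region in question. For $|\Im\zeta|\le\pi/4$ put
\[
z(\zeta)=\frac1{2\pi}\log(1+e^{-\zeta})=s-it .
\]
Then $e^{2\pi s}-1=|1+e^{-\zeta}|-1\approx|e^{-\zeta}|$ and $2\pi|t|\le|\Im\zeta|\min(1,|e^{-\zeta}|)$. Thus
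\[
T(s)\approx e^{\Re\zeta},\qquad|t|\le C|\Im\zeta|\,\us .
\]
So Lemma \ref{quot} applies on a strip $|\Im\zeta|\le\delta_1$, with $\delta_1\le\pi/4$ absolute. Conversely, if $z=s-it$ and $|t|\le\delta\us$ with $\delta$ small, then $e^{2\pi z}-1=(e^{2\pi s}-1)(1+O(\delta))$. Hence $z=z(\zeta)$ for some $\zeta$ with $|\Im\zeta|\le C\delta$. It therefore suffices to bound the supremum of $|\Gamma_{z(\zeta)}*f|$ over $|\Im\zeta|\le\delta_1/(2p')$.

Let $\mathsf B$ be the larger of $p'$ and the $\ell^p$ norm of the operator $f\mapsto\sup_{s>0}\Gamma_s*|f|$. It is finite, because $\Gamma_s$ is a convex combination of normalized characteristic functions of balls. For $j,k\in\Z$ define
\[
V_k(\zeta)f=\Gamma_{z(\zeta+k\log2)}*f-P_{2^k}f,\qquad U_j(\zeta)f=\big(V_k(\zeta)\Delta_{k+j}f\big)_k .
\]
We may let $k$ run over a finite set, since the bounds will not depend on it. We make two estimates for $U_j(\zeta)$.

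Suppose first that $\zeta$ is real. The map $(f_k)\mapsto(\Gamma_{z(\zeta+k\log2)}*f_k)$ has norm at most $1$ on $\ell^1(\Z^d;\ell^1)$ and at most $\mathsf B$ on $\ell^p(\Z^d;\ell^\infty)$. So it has norm at most $\mathsf B^{1/2}$ on $\ell^r(\Z^d;\ell^2)$, where $r'=2p'$. The same holds for $(f_k)\mapsto(P_{2^k}f_k)$. By \eqref{LP},
\begin{equation}\label{U1}
\|U_j(\zeta)\|_{\ell^r\to\ell^r(\ell^2)}\le Cp'\,\mathsf B^{1/2}\qquad(\Im\zeta=0).
\end{equation}

Next let $|\Im\zeta|\le\delta_1$, and write $m_k=\min(2^k\omega,(2^k\omega)^{-1})$. By Lemma \ref{quot} the multiplier of $V_k(\zeta)$ is at most $Ce^{|\Re\zeta|}m_k$ in modulus. That of $\Delta_k$ is at most $Cm_k$. Since $m_km_{k+j}\le2^{-|j|}$ and $\sum_km_k\le C$, Plancherel's theorem gives
\begin{equation}\label{U2}
\|U_j(\zeta)\|_{\ell^2\to\ell^2(\ell^2)}\le Ce^{|\Re\zeta|}2^{-|j|/2}\qquad(|\Im\zeta|\le\delta_1).
\end{equation}

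We have $1/p=(1-\vartheta)/r+\vartheta/2$ with $\vartheta=1/(p'-1)\ge1/p'$. For each $\eta$ with $|\eta|\le\delta_1$, apply Stein's interpolation theorem to the analytic family $e^{-\zeta^2}U_j(\zeta)$, with \eqref{U1} on the line $\Im\zeta=0$ and \eqref{U2} on the line $\Im\zeta=\eta$. This gives a bound on the line $\Im\zeta=\vartheta\eta$. Letting $\eta$ vary, we obtain
\[
\|U_j(\zeta)\|_{\ell^p\to\ell^p(\ell^2)}\le Cp'\,\mathsf B^{1/2}2^{-|j|/(2p')}
\]
on the rectangle $\mathcal R=\{|\Re\zeta|\le2,\ |\Im\zeta|\le\delta_1/p'\}$. Summing over $j$,
\begin{equation}\label{sq}
\Big\|\Big(\sum_k|V_k(\zeta)f|^2\Big)^{1/2}\Big\|_p\le C(p')^2\,\mathsf B^{1/2}\|f\|_p\qquad(\zeta\in\mathcal R).
\end{equation}

The function $\zeta\mapsto V_k(\zeta)f(x)$ is analytic. If $|\Re\zeta|\le1$ and $|\Im\zeta|\le\delta_1/(2p')$, the mean value property on a disc of radius $\delta_1/(2p')$ bounds its modulus at $\zeta$ by $Cp'$ times the average of its modulus over $\mathcal R$. Together with \eqref{sq} and \eqref{LP}, this yields
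\begin{equation}\label{boot}
\Big\|\sup_{|\Im\zeta|\le\delta_1/(2p')}|\Gamma_{z(\zeta)}*f|\Big\|_p\le C(p')^3\,\mathsf B^{1/2}\|f\|_p.
\end{equation}
As $\zeta$ runs over $\R$, $z(\zeta)$ runs over $(0,\infty)$. Hence $\mathsf B\le C(p')^3\mathsf B^{1/2}$, so that $\mathsf B\le C(p')^6$. Substituting this in \eqref{boot} proves the proposition.
\end{proof}

\section{The remaining arcs}

Write $n=\lambda^2$, and let $\Pi_s(n)=N(\lambda)e^{-2\pi sn}\theta(s)^{-d}$ be the mass that $\Gamma_s$ gives to the sphere $|y|=\lambda$. For every $s>0$,
\begin{equation}\label{rep}
A_\lambda f=\frac1{\Pi_s(n)}\int_\T e(-nt)\,\gamma_{s,t}*f\,dt .
\end{equation}
We need two more facts. The first selects $s$, and the second is a maximal estimate attached to a single fraction. Let $\mathcal S=\{2^{-k/d}:k=1,2,\dots\}$.

\begin{lemma}\label{llt}
There is an absolute constant $n_0$ with the following property. For $d\ge5$ and $n\ge n_0$ there is $s=s(n)\in\mathcal S\cup[1,\infty)$ such that, with $D=de^{-2\pi s}$,
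\[
n\approx D/\us\qquad\text{and}\qquad\Pi_s(n)\ge c\,\us\,D^{-1/2}.
\]
\end{lemma}

\begin{lemma}\label{arc}
Fix a reduced fraction $a/q$, a real $\tau$ and $0<\rho\le1$, and put $H=q(1+|\tau|)$. Let $\mathcal S'$ be a set of $s\in\mathcal S$ for which $sH^2\le4$ and $\sup_\xi|\mu_{s,a/q+s\tau}(\xi)|\le\rho$. Then
\[
\Big\|\sup_{s\in\mathcal S'}|\gamma_{s,a/q+s\tau}*f|\Big\|_2\le Cd\,\rho^d\log(2H/\rho)\,\|f\|_2.
\]
\end{lemma}

We postpone the proofs to Section 8 and deduce Theorem \ref{T2}.

Since $2-p_d\ge1/3$ and $A_\star$ is a contraction on $\ell^\infty$, it suffices by interpolation to treat $p_d<p\le2$. Put $\eps=p-p_d$, so that $\eps<1$ and $p'\le2/\eps$. Take $\delta=c\eps\le1/2$ with $c$ so small that, by Proposition \ref{sector},
\[
\Gamma_\star f=\sup_{s>0}\sup_{|t|\le\delta\us}|\Gamma_{s-it}*f|\qquad\text{satisfies}\qquad\|\Gamma_\star f\|_p\le C\eps^{-6}\|f\|_p.
\]
The values $n<n_0$ contribute at most $n_0\|f\|_p$. For the others, \eqref{rep} with $s=s(n)$ gives
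\begin{equation}\label{abs}
|A_\lambda f|\le C\,\frac{D^{1/2}}{\us}\int_\T|\gamma_{s,t}*f|\,dt .
\end{equation}

Consider first the two arcs where $\|2t\|\le\delta\us$. On the arc about $0$ we write $\gamma_{s,t}=\mu_{s,t}(0)^d\,\Gamma_{s-it}$. Lemma \ref{gap} gives $|\mu_{s,t}(0)|^d\le\exp(-cDt^2/\us^2)$ there, and so this arc contributes at most $C\Gamma_\star f$ to \eqref{abs}. Next, $e(|y|^2/2)$ is the character $J(y)=(-1)^{y_1+\dots+y_d}$. Hence $|\gamma_{s,t+1/2}*f|=|\gamma_{s,t}*(Jf)|$, and the arc about $1/2$ contributes at most $C\Gamma_\star(Jf)$.

Let $Y_nf$ be the contribution to \eqref{abs} of the remaining set $\|2t\|>\delta\us$. On that set Lemma \ref{gap} gives
\begin{equation}\label{small}
\sup_\xi|\mu_{s,t}(\xi)|\le\exp(-c\eps^2e^{-2\pi s}).
\end{equation}

If $s(n)\ge1$, then $D\approx n$. Convolution with $\gamma_{s,t}$ then has norm at most $e^{-c\eps^2n}$ on $\ell^2$, and at most $1$ on $\ell^1$. So its norm on $\ell^p$ is at most $e^{-c\eps^3n}$, and
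\[
\sum_{n:\ s(n)\ge1}\|Y_nf\|_p\le C\sum_{n\ge1}n^{1/2}e^{-c\eps^3n}\|f\|_p\le C\eps^{-9/2}\|f\|_p.
\]

If $s(n)\in\mathcal S$, we use \eqref{dir} and $D\le d$ to get
\begin{equation}\label{Ysum}
\sup_{n:\ s(n)\in\mathcal S}Y_nf\le Cd^{1/2}\sum_{q\ge1}\sum_a\int_\R Z_{a/q,\tau}f\,d\tau,\qquad Z_{a/q,\tau}f=\sup_s|\gamma_{s,a/q+s\tau}*f|.
\end{equation}
The last supremum is over those $s\in\mathcal S$ with $sH^2\le4$ and $\|2(a/q+s\tau)\|>\delta s$. By \eqref{small} and \eqref{w1}, Lemma \ref{arc} applies to it with
\[
\rho=\min\big(e^{-c\eps^2},CH^{-1/2}\big),
\]
and $\log(2H/\rho)\le C\log(2H)$. On the other hand $|\gamma_{s,t}|=\Gamma_s$. So by Proposition \ref{sector}, $Z_{a/q,\tau}$ has norm at most $C(r')^6$ on $\ell^r$ for every $1<r\le2$.

We interpolate between these two bounds. Let
\[
\nu=\frac d{p'}-2=\frac{(d-2)\eps}p\ge\frac{3d\eps}{10},\qquad\alpha=\frac{4+\nu}d=\frac2{p'}-\frac\nu d\in(0,1),
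\]
and define $r$ by $1/p'=\alpha/2+(1-\alpha)/r'$. Then $2\le r'=2d(1-\alpha)/\nu\le7/\eps$. The Riesz--Thorin theorem, applied to the linearized supremum, gives
\[
\|Z_{a/q,\tau}f\|_p\le C\eps^{-6}\,d\,\log(2H)\,\rho^{4+\nu}\|f\|_p.
\]
Since $\nu-\eps\ge\nu/3\ge d\eps/10$,
\[
\rho^{4+\nu}=\rho^{4+\eps}\rho^{\nu-\eps}\le CH^{-2-\eps/2}e^{-cd\eps^3}.
\]
Also $\log(2H)\le C\eps^{-1}H^{\eps/4}$, and
\[
\sum_{q\ge1}q\int_\R\big(q(1+|\tau|)\big)^{-2-\eps/4}\,d\tau\le C\eps^{-1}.
\]
The $\ell^p$ norm of \eqref{Ysum} is therefore at most
\[
C\eps^{-8}d^{3/2}e^{-cd\eps^3}\|f\|_p\le C\eps^{-25/2}\|f\|_p.
\]
This proves the inequality in Theorem \ref{T2}. The last assertion of the theorem follows because $p-p_d$ increases with $d$.

\section{Proofs of Lemmas \ref{llt} and \ref{arc}}

\begin{proof}[Proof of Lemma \ref{llt}]
This is a local limit theorem, uniform in $s$. Let $X$ be the square of an integer $m$ chosen with probability $e^{-2\pi sm^2}/\theta(s)$. Write $\bar X(s)$ for its mean and put $\sigma^2=d\operatorname{Var}X$. Then
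\begin{equation}\label{mom}
\bar X(s)\approx e^{-2\pi s}\us^{-1},\qquad\sigma\approx D^{1/2}\us^{-1},\qquad\mathbb E|X-\bar X|^3\le Ce^{-2\pi s}\us^{-3}.
\end{equation}
Indeed, for $s\ge1$ the terms $|m|\le1$ dominate. For $s\le1$ the moments of $sX$ are continuous in $s$, and as $s\to0$ they tend to those of the square of a nondegenerate Gaussian variable.

The function $s\mapsto d\,\bar X(s)$ decreases from $\infty$ to $0$, with derivative $-2\pi\sigma^2$. So it equals $n$ at a unique point $s^*$. If $s^*\ge1$ take $s=s^*$. Otherwise take $s\in\mathcal S$ with $s\le s^*<2^{1/d}s$, so that $s^*-s\le s/d$. In both cases
\begin{equation}\label{shift}
n\approx D/\us,\qquad|n-d\,\bar X(s)|\le C\sigma d^{-1/2},\qquad D\ge c\min(d,n).
\end{equation}

Now $\mu_{s,t}(0)=\mathbb E\,e(tX)$, and
\[
\sigma\,\Pi_s(n)=\sigma\int_{-1/2}^{1/2}e(-nt)\,\mu_{s,t}(0)^d\,dt .
\]
We put $v=2\pi\sigma t$, fix a large $K$, and split the integral into three parts, assuming for the moment that $D$ is large in terms of $K$.

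For $|v|\le K$, Taylor's formula and \eqref{mom} give
\[
e(-t\bar X)\mu_{s,t}(0)=1-\frac{v^2}{2d}+O\Big(\frac{K^3}{dD^{1/2}}\Big).
\]
By \eqref{shift} and $D\le d$, the integrand is then $e^{-v^2/2}+O_K(D^{-1/2})$.

For $|v|>K$ and $|t|\le\us$, Lemma \ref{gap} bounds the integrand by $e^{-cv^2}$.

The range $\us<|t|\le1/2$ occurs only when $s<1$. There Lemma \ref{gap} gives $|\mu_{s,t}(0)|^d\le e^{-c(d-5)}|\mu_{s,t}(0)|^5$. By \eqref{dir} and \eqref{w1},
\[
\int_\T|\mu_{s,t}(0)|^5\,dt\le Cs\sum_{q\geq1}q^{-3/2}\int_\R(1+|\tau|)^{-5/2}\,d\tau\le Cs .
\]
So this range contributes at most $Cd^{1/2}e^{-cd}$ to $\sigma\Pi_s(n)$.

Choosing first $K$ and then an absolute $d_0$ large, we obtain $\sigma\Pi_s(n)\ge c$ whenever $d,n\ge d_0$. This is the desired bound.

For the finitely many $d$ with $5\le d<d_0$, we take $n_0\ge d_0$ so large that $n\ge n_0$ forces $s<1$. Then $s\approx1/n$ and $D\approx1$, and \eqref{count} gives $\Pi_s(n)\ge cn^{d/2-1}s^{d/2}\ge c's$.
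\end{proof}

\begin{proof}[Proof of Lemma \ref{arc}]
Let $m_s=\hat\gamma_{s,a/q+s\tau}$, so that $|m_s|\le\rho^d$ for $s\in\mathcal S'$. Put $x_s=\omega(q\xi)/s$, and note that $\omega(q\xi)\approx\|q\xi\|^2$. Define
\[
\beta(\xi)=(1-i\tau)^{-d/2}\prod_{j=1}^dG(a/q,\ell_j),
\]
with $\ell_j$ an integer nearest to $q\xi_j$. This function does not depend on $s$. All factors in $m_s$ and in $\beta$ have modulus at most $1$, so \eqref{w2} gives
\[
|m_s-\beta|\le C(x_s+dsH^2).
\]
Replace $\beta(\xi)$ by the nearest point of the closed disc of radius $\rho^d$ about $0$. The last inequality persists, and now $|\beta|\le\rho^d$. Next, apply \eqref{w1} to the coordinate for which $\|q\xi_j\|$ is largest, and bound the other factors by $1$. This gives
\[
|m_s|\le C\exp\big(-cx_s/(dH^2)\big).
\]
Thus, with $K=CdH^2$,
\[
|m_s-\beta e^{-x_s}|\le\min\big(2\rho^d,\ K\min(x_s,x_s^{-1})+Ks\big).
\]

For fixed $\xi$ with $\omega(q\xi)\neq0$, each of $x_s$, $x_s^{-1}$ and $s$ runs through part of a geometric progression of ratio $2^{1/d}$. If $u$ runs through the terms not exceeding $1$ of such a progression, then
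\[
\sum_u\min(\rho^d,Ku)^2\le Cd\,\rho^{2d}\log(2K\rho^{-d}).
\]
Indeed, $O(d\log(2K\rho^{-d}))$ terms have $Ku>\rho^d$, and the rest form a geometric series. Hence, for almost every $\xi$,
\[
\sum_{s\in\mathcal S'}|m_s-\beta e^{-x_s}|^2\le Cd^2\rho^{2d}\log(2H/\rho).
\]
By Plancherel's theorem, the maximal operator for the multipliers $m_s-\beta e^{-x_s}$ obeys the required bound.

Finally, $e^{-x_s}$ is the multiplier of $P_{1/s}$ acting on each coset of $q\Z^d$. So by \eqref{LP} the maximal operator for the multipliers $\beta e^{-x_s}$ has norm at most $2\rho^d$ on $\ell^2$.
\end{proof}

\section{Counter-examples}

Fix $d\ge5$. We first use the example from \cite[\S8]{MSW}, the function $f=\one_{\{0\}}$. By \eqref{count},
\[
A_\star f(x)=\frac1{N(|x|)}\gtrsim|x|^{2-d}\qquad(x\ne0).
\]
This function is not in the Lorentz space $\ell^{p_d,r}$ for any $r<\infty$. So the target space in Theorem \ref{T1} cannot be improved.

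The same example gives $\|A_\star f\|_p^p\gtrsim(p-p_d)^{-1}$ for $p_d<p\le2$. In the other direction, for any $f$, Theorem \ref{T1} and the $\ell^\infty$ bound give
\[
\#\{A_\star f>\alpha\}\lesssim\alpha^{-p_d}\sum_{|f(x)|>\alpha/2}|f(x)|^{p_d}.
\]
Integrating against $p\alpha^{p-1}d\alpha$ we get $\|A_\star f\|_p^p\lesssim(p-p_d)^{-1}\|f\|_p^p$. Since $(p-p_d)^{-1/p}\approx(p-p_d)^{-1/p_d}$, the Corollary follows.

It remains to see that the domain cannot be enlarged. Let $k$ be large. Choose disjoint sets $F_1,\dots,F_k\subset\Z^d$ with $\#F_j=2^{(k-j)d}$, such that any two points of their union are more than $2^{k+1}$ apart. Put
\[
f=\sum_{j=1}^k2^{j(d-2)}\one_{F_j}.
\]
Each term has $\ell^{p_d}$ norm $2^{k(d-2)}$, and the sizes of the sets decrease geometrically. Hence $\|f\|_{\ell^{p_d,r}}\lesssim k^{1/r}2^{k(d-2)}$ for $p_d\le r\le\infty$. On the other hand, $A_\star f(x)\gtrsim1$ whenever $0<|x-y|\le2^j$ for some $y\in F_j$, and there are $\gtrsim k2^{kd}$ such points $x$. So
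\[
\|A_\star f\|_{\ell^{p_d,\infty}}\gtrsim k^{1/p_d}2^{k(d-2)}.
\]
Letting $k\to\infty$, we conclude that $A_\star$ does not map $\ell^{p_d,r}$ to $\ell^{p_d,\infty}$ for any $r>p_d$.

\end{document}
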